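\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Finsler manifolds of nonnegative Ricci curvature]{The Cheeger--Gromoll theorem and harmonic functions of polynomial growth on Finsler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Cheeger--Gromoll structure theorem for closed Finsler manifolds of nonnegative Ricci curvature, with no Berwald, reversibility or $S$-curvature assumption. If the fundamental group is infinite, then a finite cover carries a Riemannian metric of nonnegative Ricci curvature. Hence the fundamental group is virtually abelian, and in the aspherical case the Finsler metric is locally Minkowski. We also prove Yau's finite dimensionality conjecture, with the optimal order of growth, for the nonlinear Laplacian and heat equation of a uniformly smooth and uniformly convex Finsler measure space of nonnegative weighted Ricci curvature.
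\end{abstract}

\maketitle

\section{Introduction}

On a complete Riemannian manifold with nonnegative Ricci curvature, the gradient estimate of Cheng--Yau \cite{CY} forces harmonic functions of sublinear growth to be constant. Two classical theorems describe what happens beyond this threshold. The first comes from Busemann functions of lines, which are harmonic and grow linearly. The second settled a conjecture of Yau.

\medskip
\noindent{\bf Theorem A} (\cite{CG1,CG2}). {\it A closed Riemannian manifold with $\Ric\ge0$ has a finite cover diffeomorphic to $T^k\times\Sigma$, with $\Sigma$ closed and simply connected. If $\Sigma$ is a point, the metric is flat.}

\medskip
\noindent{\bf Theorem B} (\cite{CM1,CM2,Li}). {\it On a complete Riemannian $n$-manifold with $\Ric\ge0$, the harmonic functions of polynomial growth of degree at most $q\ge1$ form a space of dimension at most $C_nq^{n-1}$.}

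\medskip
The purpose of this paper is to prove both theorems in Finsler geometry.

Using the Bochner formula of Ohta--Sturm \cite{OS2}, Xia \cite{X} extended the Cheng--Yau estimate and the Liouville theorems to Finsler measure spaces with a lower bound on the weighted Ricci curvature; see \cite{CLZ} for later developments. Ohta \cite{Oh2} showed that if this curvature is nonnegative, then a line splits the manifold as $\R\times\Sigma$, diffeomorphically and preserving the measure. Beyond this point the Riemannian arguments meet two obstacles. First, the Finsler metric need not split, and no curvature bound on $\Sigma$ is known in general, so the splitting cannot be iterated. The topological applications in \cite{Oh2} are restricted to Berwald spaces. Second, the Finsler Laplacian is nonlinear, whereas the proofs of Theorem B use orthonormal bases of harmonic functions.

We treat the classical Ricci curvature and its weighted versions together. Following \cite{LMO}, a \emph{weight} is a smooth, positively $0$-homogeneous function $\psi$ on $TM\setminus0$. It defines a curvature $\Ric_N^\psi$ for $N\in[n,\infty]$, recalled in Section 2. For $\psi=0$ this is the Ricci curvature of $F$. For the weight attached to a measure it is Ohta's $\Ric_N$. All manifolds are connected and of dimension $n\ge2$.

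Our main result is the following.

\begin{theorem}\label{main}
Let $(M^n,F)$ be a closed Finsler manifold with $\Ric\ge0$, or more generally with $\Ric_N^\psi\ge0$ for some weight $\psi$ and some $N\in[n,\infty]$.
\begin{itemize}
\item[(a)] If $\pi_1(M)$ is infinite, then a finite cover of $M$ carries a Riemannian metric $g$ and a function $f$ with
\begin{equation}\label{riem}
\Ric_g+\Hess_gf-\frac{df\otimes df}{N-n}\ge0 .
\end{equation}
If $\psi=0$, then $f=0$ and $\Ric_g\ge0$. If $b_1(M)>0$, no cover is needed.
\item[(b)] A finite cover of $M$ is diffeomorphic to $T^k\times\Sigma$, with $\Sigma$ closed and simply connected. In particular $\pi_1(M)$ contains $\Z^k$ with finite index.
\item[(c)] If $k=n$, for instance if $M$ is aspherical or $b_1(M)=n$, then $F$ is locally Minkowski.
\end{itemize}
\end{theorem}

The last term of \eqref{riem} is omitted when $N=\infty$, and when $N=n$, in which case $f$ is constant. The proof of Theorem \ref{main} also gives a splitting theorem. Here $g_v$ is the fundamental tensor of $F$.

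\begin{theorem}\label{split}
Let $(M^n,F)$ be forward and backward complete with $\Ric_N^\psi\ge0$, where $N<\infty$ or $\psi$ is bounded. Suppose that $M$ contains a line, with Busemann function $b$. Then $b$ is smooth, the Riemannian metric $g=g_{\nabla b}$ is a product $dt^2+g_\Sigma$ on $M=\R\times\Sigma$, and $f=\psi(\nabla b)$ does not depend on $t$. If the boundedness condition {\rm(B)} of Section 3 holds, then $(g,f)$ satisfies \eqref{riem}.
\end{theorem}

For Theorem B we work under the hypotheses of \cite{X}. Thus $F$ is uniformly smooth and uniformly convex:
\begin{equation}\label{unif}
\lambda F^2(w)\le g_v(w,w)\le\Lambda F^2(w)\qquad\text{for all }v,w\in T_xM,\ v\ne0 .
\end{equation}
Fix $o\in M$, put $r=d(o,\cdot)$, and let $q\ge1$. Let $\cH_q$ be the set of weak solutions of $\Delta_mu=0$ on $M$ with $|u|\le C_u(1+r)^q$. Let $\cP_q$ be the set of weak solutions of $\partial_tu=\Delta_mu$ on $M\times(-\infty,0]$ with $|u|\le C_u(1+r+\sqrt{|t|})^q$. These sets are not vector spaces in general, so we use their Hausdorff dimension $\dim$ with respect to the norms
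\begin{equation}\label{norms}
\sup\frac{|u|}{(1+r)^{2q}}\qquad\text{and}\qquad\sup\frac{|u|}{(1+r+\sqrt{|t|})^{2q}} .
\end{equation}
For a vector space this is the linear dimension.

\begin{theorem}\label{yau}
Let $(M^n,F,m)$ be a forward complete, noncompact Finsler measure space satisfying \eqref{unif} and $\Ric_N\ge0$ for some $N\in[n,\infty)$. There is $C=C(N,\lambda,\Lambda)$ such that
\[
\dim\cH_q\le Cq^{N-1},\qquad \dim\cP_q\le Cq^{N}\qquad\text{for all }q\ge1 .
\]
Moreover, there are at most $Cq^{N-1}$ linear functionals, bounded for \eqref{norms}, whose values determine each element of $\cH_q$. The same holds for $\cP_q$ with $Cq^N$ functionals.
\end{theorem}

\noindent\textbf{Remarks.}
\begin{itemize}
\item[(i)] Volume comparison \cite{Sh,Oh1} and Gromov's theorem \cite{Gr} show that $\pi_1(M)$ in Theorem \ref{main} is virtually nilpotent. This does not exclude nilmanifolds, and it gives no rigidity. We do not know a reference for (c) with $\psi=0$ even on the $2$-torus.
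\item[(ii)] When $\psi$ comes from a measure, the first assertion of Theorem \ref{split} is due to Ohta \cite{Oh2}. The new points are the case of other weights, in particular $\psi=0$, and the inequality \eqref{riem}. We do not prove \eqref{riem} on noncompact manifolds without (B).
\item[(iii)] For $N=n$ the exponents in Theorem \ref{yau} are attained by harmonic and caloric polynomials on $\R^n$. The Riemannian parabolic bound is due to Colding--Minicozzi \cite{CM3}. The exact Euclidean count is not an upper bound even for Riemannian metrics \cite{OA}.
\item[(iv)] Theorem \ref{yau} fails for general norms. If the dual norm on $\R^2$ is $\max(|p_1|,|p_2|)$, then every function $x_1+h(x_2)$ with $|h'|\le1$ is a local minimizer of the energy.
\end{itemize}

\medskip
We now describe the proofs. Weak KAM theory \cite{F} provides two solutions of the eikonal equation in each nonzero cohomology class. We compare them through the trace of the Hessian, a quasilinear elliptic operator that needs no measure, by the barrier method of Eschenburg--Heintze \cite{EH} and Andersson--Galloway--Howard \cite{AGH}. This gives a function $b$ whose gradient is parallel for $g=g_{\nabla b}$. The Ricci curvatures of $F$ and $g$ agree in the direction $\nabla b$, but in general not in other directions, so the hypothesis seems to say nothing more about $g$.

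The key observation is that the Finsler Ricci curvature has a minimum at $\nabla b$, and that \emph{its second variation there is the Ricci curvature of $g$, up to a term of favorable sign and a derivative along the flow of $\nabla b$}. The derivative disappears on averaging along the flow.

For Theorem \ref{yau} we replace orthonormal bases by covering numbers, as in the theory of finite dimensional attractors \cite{La,Ma}. The optimal exponent is obtained by sampling solutions on distance spheres only.

Here are three applications.

\begin{corollary}\label{c1}
If $(M,F)$ is closed, $\Ric\ge0$, and $\Ric>0$ in all directions at one point, then $\pi_1(M)$ is finite.
\end{corollary}

\begin{corollary}\label{c2}
The manifold $S^1\times(K3\#K3)$ has no Finsler metric with $\Ric\ge0$.
\end{corollary}

Thus obstructions coming from the Dirac operator apply to Finsler metrics. The third application is the sharp bound of Li--Tam \cite{LT} for linear growth, with its rigidity case. We obtain it only on universal covers.

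\begin{corollary}\label{c3}
Let $(M^n,F,m)$ be closed with $\Ric_N\ge0$, $N<\infty$, and let $k$ be as in Theorem \ref{main}. On the universal cover, $\cH_1$ is bi-Lipschitz equivalent to $\R^{k+1}$. Hence $\dim\cH_1\le n+1$, with equality if and only if $F$ is locally Minkowski.
\end{corollary}

Section 2 collects the background. Section 3 contains the maximum principle and the second variation argument. Theorems \ref{main} and \ref{split} are proved in Section 4, and Theorem \ref{yau} and the corollaries in Section 5.

\section{Preliminaries on Finsler geometry}

We refer to \cite{BCS,Sh,Oh3} for the facts in this section.

\subsection{Finsler manifolds}
A Finsler structure $F:TM\to[0,\infty)$ is positively $1$-homogeneous and smooth on $TM\setminus0$, and the fiberwise Hessian $g_v$ of $F^2/2$ at each $v\ne0$ is positive definite. The distance $d$ need not be symmetric. We write $B_R(x)=\{y:d(x,y)<R\}$. A \emph{line} is a geodesic $\gamma:\R\to M$ with $d(\gamma(s),\gamma(t))=t-s$ for $s\le t$.

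Let $F^*$ be the dual norm and $H=(F^*)^2/2$. The Legendre transform $p\mapsto\partial_pH(x,p)$ identifies $T^*M$ with $TM$, and we use it to regard functions on one bundle as functions on the other. The matrix $H_{ij}=\partial_{p_i}\partial_{p_j}H$ is the inverse of $g_v$. We denote by $X$ differentiation along the geodesic flow. On $T^*M$,
\begin{equation}\label{X}
X=\partial_pH\cdot\partial_x-\partial_xH\cdot\partial_p .
\end{equation}

\subsection{Gradient, Hessian and Laplacians}
The gradient of $u$ is $\nabla u=\partial_pH(x,du)$. Where $du\ne0$, the Hessian is
\[
(\nabla^2u)_{ij}=\partial_i\partial_ju-\Gamma_{ij}^k(x,\nabla u)\,\partial_ku ,
\]
with $\Gamma$ the Chern connection. Its trace and norm are taken with respect to $g_{\nabla u}$. For a weight $\psi$ we put
\begin{equation}\label{op}
\Delta_\psi u=\tr\nabla^2u-(X\psi)(\nabla u)=H_{ij}(x,du)\,\partial_i\partial_ju+\beta(x,du),
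\end{equation}
where $\beta$ is smooth for $du\ne0$.

A smooth measure $m$ determines a weight $\psi_m$ by $m=e^{-\psi_m(v)}\vol_{g_v}$. In this case $\Delta_{\psi_m}$ is the Finsler Laplacian $\Delta_mu=\dv_m\nabla u$.

\subsection{Weighted Ricci curvature and the Bochner formula}
The Ricci curvature $\Ric(v)$ is the trace of the flag curvature with pole $v$, extended $2$-homogeneously.

\begin{definition}[\cite{Oh1,LMO}]
For a weight $\psi$ and $N\in(n,\infty)$, set
\[
\Ric^\psi_\infty=\Ric+X^2\psi,\qquad \Ric_N^\psi=\Ric^\psi_\infty-\frac{(X\psi)^2}{N-n}.
\]
The condition $\Ric_n^\psi\ge0$ means that $X\psi=0$ and $\Ric\ge0$. On a Finsler measure space, $\Ric_N$ stands for $\Ric_N^{\psi_m}$.
\end{definition}

The condition $\Ric_N^\psi\ge0$ is preserved when $F(v)$ and $\psi(v)$ are replaced by $F(-v)$ and $\psi(-v)$.

Suppose that $u$ is smooth and $F(\nabla u)=1$ on an open set. Then the integral curves of $\nabla u$ are geodesics, and $\nabla^2u$ is the Riemannian Hessian of $u$ for $g_{\nabla u}$. The flag curvatures with pole $\nabla u$ are sectional curvatures of $g_{\nabla u}$. The Riccati equation gives
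\begin{equation}\label{riccati}
\nabla u\,(\Delta_\psi u)=-|\nabla^2u|^2-\Ric^\psi_\infty(\nabla u).
\end{equation}

For general functions we use the following formula.

\begin{theorem}[\cite{OS2}]
Let $m$ be a smooth measure and $u$ a smooth function. On $\{du\neq0\}$,
\begin{equation}\label{bochner}
\dv_m\Big(g_{\nabla u}^{-1}\,d\big[H(du)\big]\Big)-\nabla u\,(\Delta_mu)=\Ric_\infty^{\psi_m}(\nabla u)+|\nabla^2u|^2 .
\end{equation}
\end{theorem}

\section{Calibrated functions and the metric $g_{\nabla b}$}

In this section $(M,F)$ is forward and backward complete, $\Ric_N^\psi\ge0$, and either $N<\infty$ or $\psi$ is bounded. Put $C_0=N-1$ in the first case and $C_0=n-1+4\sup|\psi|$ in the second. The following comparison is standard; compare \cite{WW,LMO}.

\begin{lemma}\label{comp}
Let $r=d(y,\cdot)$ and $\check r=d(\cdot,y)$. Away from $y$ and the respective cut loci,
\[
\Delta_\psi r\le C_0/r,\qquad \Delta_\psi(-\check r)\ge-C_0/\check r .
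\]
\end{lemma}

\begin{proof}
Along a minimal geodesic from $y$, write $\theta=\tr\nabla^2r$ and $\sigma=\Delta_\psi r=\theta-\psi'$. We have $|\nabla^2r|^2\ge\theta^2/(n-1)$, and $r^2\sigma\to0$ as $r\to0$.

If $N<\infty$, then \eqref{riccati} and the Cauchy--Schwarz inequality give $\sigma'\le-\sigma^2/(N-1)$. Hence $(r^2\sigma)'\le N-1$. If $\psi$ is bounded, then
\[
(r^2\sigma)'\le2r\theta-\frac{r^2\theta^2}{n-1}-2r\psi'\le n-1-2r\psi' .
\]
In both cases integration gives the first inequality. The second is the first for the reversed structure.
\end{proof}

Let $u$ satisfy $u(y)-u(x)\le d(x,y)$ for all $x,y$. We call $u$ \emph{backward calibrated} if every point is the endpoint $\gamma(0)$ of a unit speed geodesic $\gamma:(-\infty,0]\to M$ along which $u(\gamma(s))-s$ is constant. We call $u$ \emph{forward calibrated} if the same holds with geodesics defined on $[0,\infty)$.

\begin{proposition}\label{max}
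Let $u^-$ be backward calibrated and $u^+$ forward calibrated. If $u^--u^+$ attains its infimum, then it is constant. In this case $b=u^-$ is smooth, and
\begin{equation}\label{par}
F(\nabla b)=1,\qquad\nabla^2b=0,\qquad(X\psi)(\nabla b)=0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: barriers.} Given $x$, let $\gamma^\mp$ be calibrated rays for $u^\mp$ at $x$. For $R>0$ put
\[
\phi_R^-=u^-(\gamma^-(-R))+d(\gamma^-(-R),\cdot),\qquad
\phi_R^+=u^+(\gamma^+(R))-d(\cdot,\gamma^+(R)).
\]
Then $\phi_R^-\ge u^-$ and $\phi_R^+\le u^+$, with equality at $x$. The rays are minimizing beyond time $R$, so both functions are smooth near $x$, with unit gradient. By Lemma \ref{comp},
\begin{equation}\label{bar}
\Delta_\psi\phi_R^-(x)\le C_0/R,\qquad\Delta_\psi\phi_R^+(x)\ge-C_0/R .
\end{equation}

Let $x$ range over a compact coordinate neighborhood $U$. For a small fixed $r_0>0$, the functions $\phi_{r_0}^\mp$ have uniformly bounded $C^2$ norm near $x$. Thus $u^-$ and $-u^+$ are locally semiconcave. For $R\ge r_0$, the triangle inequality gives $\phi_R^-\le\phi_{r_0}^-$ and $\phi_R^+\ge\phi^+_{r_0}$, with equality at $x$. So the coordinate Hessians satisfy
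\begin{equation}\label{onesided}
D^2\phi_R^-(x)\le C,\qquad D^2\phi_R^+(x)\ge-C ,
\end{equation}
with $C$ depending only on $U$.

\emph{Step 2: the difference is constant.} Let $w=u^--u^+-\min(u^--u^+)$, and suppose that $w\not\equiv0$. Inside some $U$ there is a coordinate ball, with center $z$ and radius $s$, whose closure contains exactly one zero $x_0$ of $w$, lying on its boundary. We may assume that the coordinate ball $B'$ of radius $s/2$ about $x_0$ lies in $U$. Put
\[
h(x)=e^{-a|x-z|^2}-e^{-as^2}.
\]
For small $\delta>0$ we have $\delta|D^2h|\le1$ on $B'$ and $w-\delta h>0$ on $\partial B'$. Since $w-\delta h$ vanishes at $x_0$, it attains its minimum over $\overline{B'}$ at an interior point $x$.

Take the barriers at this point. Then $\phi_R^--\phi_R^+-\delta h$ has a local minimum at $x$, so at $x$
\[
d\phi_R^--d\phi_R^+=\delta\,dh,\qquad D^2\phi_R^--D^2\phi_R^+\ge\delta D^2h .
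\]
Together with \eqref{onesided}, this bounds $|D^2\phi_R^\mp(x)|$ independently of $a$, $\delta$ and $R$. The coefficients in \eqref{op} are Lipschitz on the unit cotangent bundle over $U$, and $H_{ij}$ is uniformly positive there. Therefore, at $x$,
\begin{align*}
\Delta_\psi\phi_R^--\Delta_\psi\phi_R^+
&\ge\delta\big(H_{ij}(x,d\phi_R^-)\,\partial_i\partial_jh-C|dh|\big)\\
&\ge\delta\,(ca^2-Ca)\,e^{-a|x-z|^2},
\end{align*}
with $c,C>0$ independent of $a,\delta,R$. Choose $a>C/c$, then $\delta$, and let $R\to\infty$. This contradicts \eqref{bar}. Hence $w\equiv0$.

\emph{Step 3: regularity.} Now $b$ is locally semiconcave and semiconvex, so $b\in C^{1,1}_{\rm loc}$ and $F(\nabla b)=1$. At each point where $b$ is twice differentiable, comparison with the two barriers and \eqref{bar} give $\Delta_\psi b=0$. This is a linear elliptic equation for $b$ with locally Lipschitz coefficients, and Schauder theory shows that $b$ is smooth. By \eqref{riccati} and $\Ric^\psi_\infty\ge0$ we get $\nabla^2b=0$. Then $\Delta_\psi b=0$ gives $(X\psi)(\nabla b)=0$.
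\end{proof}

Let $b$ be a smooth function satisfying \eqref{par}, and put
\[
g=g_{\nabla b},\qquad f=\psi(\nabla b),\qquad\Sigma=b^{-1}(0).
\]
The field $\nabla b$ is a parallel unit field for $g$. It is complete, because its integral curves are geodesics of $F$. Its flow therefore identifies $M$ with $\R\times\Sigma$ in such a way that
\begin{equation}\label{prod}
b=t,\qquad\nabla b=\partial_t,\qquad g=dt^2+g_\Sigma,\qquad\partial_tf=0 .
\end{equation}
The fiber derivatives of $H$ and $\psi$ at the covector $db$ are tensor fields on $M$. We consider the following condition, in which norms and covariant derivatives refer to $g$.

\begin{itemize}
\item[(B)] The tensors $\partial_p^3H(db)$, $\partial_p^4H(db)$, $\partial_p\psi(db)$, $\partial_p^2\psi(db)$ and their first covariant derivatives are bounded on each integral curve of $\nabla b$.
\end{itemize}

Condition (B) is automatic if $F$, $\psi$ and $db$ descend to a closed manifold.

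\begin{proposition}\label{key}
If $b$ satisfies \eqref{par} and {\rm(B)}, then $(g,f)$ satisfies \eqref{riem}.
\end{proposition}

\begin{proof}
By \eqref{prod}, it suffices to prove \eqref{riem} on vectors tangent to $\Sigma$. Write points as $(t,y)$ and covectors as $(\tau,\eta)$, with $\eta\in T_y^*\Sigma$. At $db=(1,0)$ we have $H=\frac12$, $\partial_pH=\partial_t$ and $\partial_p^2H=g^{-1}$. By homogeneity, near this covector,
\begin{equation}\label{Hexp}
H=\frac{\tau^2}2+\frac{|\eta|^2}2+\frac1{6\tau}A(\eta,\eta,\eta)+O(|\eta|^4).
\end{equation}
Here $|\eta|$ is the norm of $g_\Sigma$, which does not depend on $t$, and $A=A(t,y)$ is the restriction of $\partial_p^3H(db)$. All expansions in this proof are Taylor expansions of smooth functions, so they may be differentiated.

Introduce the measure $\mu=e^{-f}\vol_g$, which is invariant under translation in $t$. The weight
\[
\chi=\psi-\psi_\mu=\psi-f+\tfrac12\log\det\big(g\,\partial_p^2H\big)
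\]
vanishes at $db$, and $\Ric^\psi_\infty=\Ric_\infty^{\psi_\mu}+X^2\chi$.

Fix $y_0\in\Sigma$ and $\eta_0\in T^*_{y_0}\Sigma$. Choose a function $w$ on $\Sigma$ with $dw(y_0)=\eta_0$ and $\Hess_{g_\Sigma}w(y_0)=0$. Let $u=t+\varepsilon w(y)$, and let $\Gamma(\varepsilon)$ be the left side of \eqref{bochner} for $u$ and $\mu$ at the point $(t,y_0)$. Suppose first that $n<N<\infty$. By \eqref{bochner} and the curvature hypothesis,
\begin{equation}\label{ineq}
\Gamma(\varepsilon)+(X^2\chi)(du)-\frac{(X\psi)(du)^2}{N-n}
=\Ric_N^\psi(\nabla u)+|\nabla^2u|^2\ge0 .
\end{equation}
We expand the three terms on the left in $\varepsilon$.

\emph{The first term.} Let $\nabla^\Sigma$ be the gradient of $g_\Sigma$. Let $\dv_f$ and $\Delta_f$ be the divergence and Laplacian of $(\Sigma,g_\Sigma,e^{-f}\vol_{g_\Sigma})$. From \eqref{Hexp},
\begin{align*}
H(du)&=\tfrac12+\tfrac12\varepsilon^2|dw|^2+O(\varepsilon^3),\\
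\nabla u&=\partial_t+\varepsilon\nabla^\Sigma w+\tfrac12\varepsilon^2A(dw,dw,\cdot)+O(\varepsilon^3),\\
\Delta_\mu u&=\varepsilon\Delta_fw+\tfrac12\varepsilon^2\dv_fA(dw,dw,\cdot)+O(\varepsilon^3).
\end{align*}
Since $g_{\nabla u}=g+O(\varepsilon)$, and $w$ and $\Delta_fw$ do not depend on $t$, we obtain
\[
\Gamma(\varepsilon)=\varepsilon^2\Big[\tfrac12\Delta_f|dw|^2-\langle dw,d\Delta_fw\rangle-\tfrac12\partial_t\dv_fA(dw,dw,\cdot)\Big]+O(\varepsilon^3).
\]
Put $v=\nabla^\Sigma w(y_0)$. By the Riemannian Bochner formula and the choice of $w$, the first two terms in the bracket add up to $(\Ric_g+\Hess_gf)(v,v)$.

\emph{The other two terms.} On $\{\tau=1\}$ write
\[
\chi=\chi_1+\chi_2+O(|\eta|^3),\qquad\psi=f+\psi_1+O(|\eta|^2),
\]
where $\chi_j$ and $\psi_j$ are homogeneous polynomials of degree $j$ in $\eta$, with coefficients depending on $(t,y)$. Let $X_\Sigma$ generate the geodesic flow of $g_\Sigma$ on $T^*\Sigma$. It commutes with $\partial_t$ and raises the degree in $\eta$ by one. By \eqref{X} and \eqref{Hexp}, the operator $X-\tau\partial_t-X_\Sigma$ raises the order of vanishing in $\eta$ by at least two. Hence, on $\{\tau=1\}$,
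\begin{align*}
X^2\chi&=\partial_t^2\chi_1+\partial_t\big(\partial_t\chi_2+2X_\Sigma\chi_1\big)+O(|\eta|^3),\\
X\psi&=X_\Sigma f+\partial_t\psi_1+O(|\eta|^2).
\end{align*}
We evaluate these at $\eta=\varepsilon\eta_0$, noting that $(X_\Sigma f)(\eta_0)=df(v)$.

\emph{Averaging.} The left side of \eqref{ineq} is nonnegative and vanishes at $\varepsilon=0$. So its coefficient of $\varepsilon^2$ is nonnegative. Using $(df(v)+\partial_t\psi_1)^2\ge df(v)^2+2df(v)\,\partial_t\psi_1$, we find
\begin{equation}\label{avg}
(\Ric_g+\Hess_gf)(v,v)-\frac{df(v)^2}{N-n}\ \ge\ \Psi'(t)\qquad\text{for all }t\in\R,
\end{equation}
where
\[
\Psi(t)=\tfrac12\dv_fA(dw,dw,\cdot)-\partial_t\chi_2-2X_\Sigma\chi_1+\frac{2\,df(v)}{N-n}\,\psi_1
\]
is evaluated at $(t,y_0,\eta_0)$. By (B), the function $\Psi$ is bounded. The left side of \eqref{avg} does not depend on $t$. Averaging over $[0,T]$ and letting $T\to\infty$ shows that it is nonnegative.

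For $N=\infty$ or $N=n$, the same argument applies with the terms containing $N-n$ omitted. When $N=n$, the identity $X\psi=0$ also gives $df(v)+\partial_t\psi_1=0$, and averaging gives $df=0$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{split}}

\noindent\textit{Proof of Theorem \ref{split}.}
For a line $\gamma$, consider the Busemann functions
\[
u^-(x)=\lim_{s\to\infty}\big(d(\gamma(-s),x)-s\big),\qquad
u^+(x)=\lim_{s\to\infty}\big(s-d(x,\gamma(s))\big).
\]
Limits of minimal geodesics from $\gamma(-s)$ to $x$, and from $x$ to $\gamma(s)$, show that $u^-$ is backward calibrated and $u^+$ is forward calibrated. The triangle inequality gives $u^-\ge u^+$, with equality on $\gamma$. By Proposition \ref{max}, $b=u^-=u^+$ satisfies \eqref{par}. The theorem follows from \eqref{prod} and Proposition \ref{key}.\qed

\medskip
On a closed manifold we need calibrated functions that are equivariant under the deck group. For $\xi\in H^1(M;\R)={\rm Hom}(\pi_1(M),\R)$, put
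\[
c(\xi)=\inf\Big\{\max_MF^*(\omega):\ \omega\text{ is a smooth closed $1$-form in the class }\xi\Big\}.
\]
This function is convex and positively homogeneous. It is positive for $\xi\ne0$, because the value of $\xi$ on a loop is at most $c(\xi)$ times the length of the loop.

\begin{theorem}[Weak KAM theorem, \cite{F,CIPP}]\label{kam}
Let $(M,F)$ be closed and $c(\xi)=1$. On the universal cover there are a backward calibrated function $u^-$ and a forward calibrated function $u^+$ such that $u^\pm\circ\gamma=u^\pm+\xi(\gamma)$ for all $\gamma\in\pi_1(M)$.
\end{theorem}

The references treat smooth Tonelli Hamiltonians. To apply them, smooth $H$ near the zero section. This changes neither the flow on the level $\{H=\frac12\}$ nor the fact that $\frac12$ is the critical value of the class $\xi$.

Now assume that $M$ is closed and $\Ric_N^\psi\ge0$. The universal cover $\widetilde M$ satisfies the hypotheses of Section 3. Let $\Omega$ be the set of closed $1$-forms on $M$ whose primitives on $\widetilde M$ satisfy \eqref{par}, with the $C^0$ topology.

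\begin{lemma}\label{forms}
The map $\omega\mapsto[\omega]$ is a homeomorphism from $\Omega$ onto $\{c=1\}$. For each $x\in M$, the map $\omega\mapsto\omega(x)$ is injective on $\Omega$.
\end{lemma}

\begin{proof}
Let $\omega\in\Omega$. Any cohomologous form equals $\omega+dh$, and $dh$ vanishes somewhere. Hence $c([\omega])=1$.

Conversely, let $c(\xi)=1$ and take $u^\pm$ from Theorem \ref{kam}. The difference $u^--u^+$ descends to $M$, so it attains its minimum. By Proposition \ref{max}, $du^-$ descends to an element of $\Omega$ in the class $\xi$.

The primitive of an element of $\Omega$ is both forward and backward calibrated, by the integral curves of its gradient. So Proposition \ref{max} also shows that each class contains at most one element of $\Omega$.

Finally, $\nabla^2b=0$ is the system $\partial_j\omega_i=\Gamma^k_{ij}(x,\omega)\,\omega_k$ for $\omega=db$. Along any curve this is an ordinary differential equation with smooth coefficients on the unit cotangent bundle. Hence $\omega$ is determined by $\omega(x)$, and $\Omega$ is compact by the Arzel\`a--Ascoli theorem. The continuous bijection $\omega\mapsto[\omega]$ is therefore a homeomorphism.
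\end{proof}

\noindent\textit{Proof of Theorem \ref{main}.}
(a) Let $r$ be the distance from a point of $\widetilde M$. In polar coordinates, inside the cut locus, the density $J$ of $e^{-\psi(\nabla r)}\vol_{g_{\nabla r}}$ satisfies
\[
\partial_r\log J=\Delta_\psi r\le C_0/r .
\]
Since $M$ is compact, this volume form is uniformly comparable to the lift of any smooth measure on $M$. So $\widetilde M$ has polynomial volume growth, and $\pi_1(M)$ has polynomial growth. By Gromov's theorem \cite{Gr}, it is virtually nilpotent. If it is infinite, some finite cover $M'$ has $b_1(M')>0$. When $b_1(M)>0$ we take $M'=M$.

By Lemma \ref{forms} for $M'$, there is a function $b$ on $\widetilde M$ satisfying \eqref{par} whose differential descends to $M'$. Then $g=g_{\nabla b}$ and $f=\psi(\nabla b)$ descend to $M'$, and (B) holds. Proposition \ref{key} gives \eqref{riem}.

(b) If $\pi_1(M)$ is finite, take $\Sigma=\widetilde M$. Otherwise, by (a), a finite cover has a Riemannian metric with $\Ric_g+\Hess_gf\ge0$. The conclusion of Theorem A holds for closed manifolds under this inequality, by Lichnerowicz \cite{Lic}; see \cite[Section 6]{WW}.

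(c) We have $b_1(M)\le k\le n$. If $M$ is aspherical, then $\Sigma$ is closed and contractible, hence a point. So in both of the stated cases $k=n$.

Assume that $k=n$. Passing to a finite cover, we may suppose that $M$ is a torus. By Lemma \ref{forms}, $\Omega$ is homeomorphic to $S^{n-1}$, and $\omega\mapsto\omega(x)$ is a continuous injection of $\Omega$ into the unit sphere of $T_x^*M$. By invariance of domain it is onto. Thus every unit vector is the value of $\nabla b$ for some $b$ satisfying \eqref{par}.

The flag curvatures with pole $\nabla b$ are sectional curvatures of the product metric \eqref{prod} on planes containing $\partial_t$, so they vanish. Hence $F$ has zero flag curvature. A closed Finsler manifold of zero flag curvature is locally Minkowski, by Akbar-Zadeh's theorem \cite{AZ}; see \cite[Chapter 12]{BCS}.\qed

\section{Proofs of Theorem \ref{yau} and the corollaries}

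Let $(M,F,m)$ be as in Theorem \ref{yau}. The constants $C$, $c$, $\rho$, $\alpha$ and $\theta$ below depend only on $N,\lambda,\Lambda$. By \eqref{unif}, $d(x,y)\le\rho\,d(y,x)$ for some $\rho\geq1$, and $F$ is uniformly comparable to a Riemannian metric $g_0$. We use the Bishop--Gromov inequality \cite{Oh1},
\begin{equation}\label{BG}
m(B_R(x))\le(R/s)^N\,m(B_s(x))\qquad(0<s\le R),
\end{equation}
and the scale invariant $L^2$ Poincar\'e inequality on balls \cite[Theorem 3.2]{X}.

If $u$ and $v$ are harmonic, then $w=u-v$ is a weak solution of the linear equation
\[
\dv_m(\mathbf A\,dw)=0,\qquad\mathbf A=\int_0^1\partial_p^2H(x,dv+s\,dw)\,ds ,
\]
where we put $\mathbf A=g_0^{-1}$ at points with $du=dv=0$. By \eqref{unif}, $\mathbf A$ is symmetric and uniformly elliptic with respect to $g_0$. Likewise, the difference of two solutions of the heat equation solves $\partial_tw=\dv_m(\mathbf A\,dw)$.

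Such functions $w$ obey the maximum principle. Volume doubling and the Poincar\'e inequality imply the Harnack inequality for these equations \cite{SC,St}, and hence the H\"older estimate
\begin{equation}\label{holder}
|w(x,t)-w(y,t')|\le C\Big(\frac{d(x,y)+\sqrt{t-t'}}{s}\Big)^{\alpha}\sup_{B_s(x)\times(t-s^2,t]}|w|
\end{equation}
for $(y,t')\in B_s(x)\times(t-s^2,t]$. For harmonic functions the time variable is ignored.

Put $R_j=(1+1/q)^j$ for $j\ge0$. Define
\[
D_j=\{r\le R_j\}\quad\text{or}\quad D_j=\{r\le R_j\}\times[-R_j^2/q,\,0]
\]
in the elliptic and the parabolic case respectively, and let $\|w\|_j=\sup_{D_j}|w|$.

\begin{lemma}\label{net}
There are an integer $P$ and sets $P_j\subset D_j$ of at most $P$ points such that every difference $w$ of two solutions satisfies
\begin{equation}\label{squeeze}
\|w\|_j\le\max_{P_j}|w|+\tfrac1{16}\|w\|_{j+1}\qquad(j\ge0).
\end{equation}
Here $P\le Cq^{N-1}$ in the elliptic case and $P\le Cq^N$ in the parabolic case.
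\end{lemma}

\begin{proof}
Write $R=R_j$, $s=R/q$ and $\sigma=\theta s$, where $\theta\le1/(2\rho)$ will be chosen small. Take a maximal set $S\subset\{r=R\}$ such that the balls $B_\sigma(y)$, $y\in S$, are disjoint. Every point $x$ with $r(x)=R$ then satisfies $d(x,y)\le(1+\rho)\sigma$ for some $y\in S$.

These balls lie in the annulus $\{R-\rho\sigma\le r<R+\sigma\}$. By \eqref{BG} at $o$, the annulus has measure at most $C(\sigma/R)\,m(B_{2R}(o))$. Since $B_{2R}(o)\subset B_{(\rho+2)R}(y)$, inequality \eqref{BG} at $y$ shows that each ball has measure at least $c(\sigma/R)^N m(B_{2R}(o))$. Therefore
\[
\#S\le C(q/\theta)^{N-1}.
\]

In the elliptic case take $P_j=S$. The maximum of $|w|$ on $D_j$ is attained at a point $x$ with $r(x)=R$, and $B_s(x)\subset D_{j+1}$. By \eqref{holder},
\[
|w(x)|\le\max_S|w|+C\theta^\alpha\|w\|_{j+1}.
\]
Choose $\theta$ with $C\theta^\alpha\le1/16$.

In the parabolic case, the maximum is attained at a point $(x,t)$ of the bottom or the lateral boundary of $D_j$. Since $R_{j+1}^2/q-R_j^2/q\ge s^2$, the cylinder $B_s(x)\times(t-s^2,t]$ lies in $D_{j+1}$. On the bottom, take the centers of a maximal disjoint family of $\sigma$-balls centered in $\{r\le R\}$. There are at most $C(q/\theta)^N$ of them. On the lateral boundary, take the points of $S$ at the times $-R^2/q+i\sigma^2\le0$, $i=0,1,\dots$. There are at most $1+q/\theta^2$ such times. This gives at most $Cq^N$ points in all, and \eqref{squeeze} follows from \eqref{holder} as before.
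\end{proof}

\noindent\textit{Proof of Theorem \ref{yau}.}
We treat both cases together. Put $Q=(1+1/q)^q\in[2,e)$, so that $R_j^q=Q^j$. The norm \eqref{norms} is equivalent to
\[
\|u\|_*=\sup_{j\ge0}Q^{-2j}\|u\|_j .
\]
Let $K$ be the set of solutions with $\|u\|_j\le Q^j$ for all $j$. Positive multiples of solutions are solutions, so $\cH_q$, respectively $\cP_q$, is the increasing union of the sets $aK$, $a=1,2,\dots$.

Suppose that a set of solutions has diameter at most $D$ for $\|\cdot\|_{j+1}$. At each point of $P_j$, its values lie in an interval of length $D$. Divide each of these intervals into $16$ equal parts. By \eqref{squeeze}, this partitions the set into at most $16^P$ pieces, each of diameter at most $D/8\le Q^{-2}D$ for $\|\cdot\|_j$.

Fix $J\ge1$. The set $K$ has diameter at most $2Q^J$ for $\|\cdot\|_J$. Apply the subdivision successively for $j=J-1,\dots,0$. We obtain at most $16^{PJ}$ pieces, and any $u,v$ in the same piece satisfy
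\[
\|u-v\|_j\le2Q^JQ^{-2(J-j)}=2Q^{2j-J}\qquad(0\le j\le J).
\]
For $j>J$ the same bound follows from $\|u-v\|_j\le2Q^j$. Put $\varepsilon=Q^{-J}$. Since $Q\ge2$, we have covered $K$ by at most $\varepsilon^{-4P}$ sets of diameter at most $2\varepsilon$ for $\|\cdot\|_*$. Hence $\dim K\le4P$, and the dimension bounds follow.

For the last assertion we use a random projection, in the spirit of \cite{Ma}. Let $(z_i)$ be a dense sequence in $M$, respectively in $M\times(-\infty,0]$. Choose $c_i>0$ with $c_i|w(z_i)|\le2^{-i}\|w\|_*$ for all $w$. Put $\ell=8P+1$ and
\[
L_\nu(w)=\sum_{i\ge1}a_{\nu i}\,c_i\,w(z_i),\qquad\nu=1,\dots,\ell,
\]
where the $a_{\nu i}$ are independent and uniformly distributed in $[-1,1]$. Then $|L_\nu(w)|\le\|w\|_*$.

Fix $i$ and $\delta>0$. The set $\{w\in K-K:|w(z_i)|\ge\delta\}$ is covered by at most $\varepsilon^{-8P}$ of its subsets, each of diameter at most $4\varepsilon$. Pick one element $w$ in each. If all the $L_\nu$ vanish at some element of the subset, then $|L_\nu(w)|\le4\varepsilon$ for all $\nu$. Conditioning on the variables other than $a_{1i},\dots,a_{\ell i}$, we see that this has probability at most $(4\varepsilon/(c_i\delta))^\ell$. Sum over the subsets and let $J\to\infty$. Since $\ell>8P$, almost surely the $L_\nu$ have no common zero on the set.

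A countable union over $i$ and $\delta$ shows that, almost surely, $(L_1,\dots,L_\ell)$ is injective on $K$. It is then injective on every $aK$, and on their union.\qed

\medskip
\noindent\textit{Proof of Corollary \ref{c1}.}
If $\pi_1(M)$ were infinite, the proof of Theorem \ref{main}(a) would give a function $b$ on $\widetilde M$ satisfying \eqref{par}. By \eqref{riccati}, $\Ric(\nabla b)=0$ at every point. This contradicts the hypothesis.\qed

\medskip
\noindent\textit{Proof of Corollary \ref{c2}.}
Otherwise, by Theorem \ref{main}(a), the manifold has a Riemannian metric with $\Ric\ge0$. By \cite{CG1}, its universal cover is isometric to $\R\times\Sigma$, where $\Sigma$ is closed and homotopy equivalent to $K3\#K3$. So $\Sigma$ is a spin $4$-manifold with nonnegative scalar curvature and signature $\pm32$, and its Dirac operator has index $\mp4$. By the Lichnerowicz formula, all harmonic spinors are parallel. The half-spinor bundles have rank $2$, so the index has absolute value at most $2$, a contradiction.\qed

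\medskip
\noindent\textit{Proof of Corollary \ref{c3}.}
If $k=0$, then $\widetilde M$ is compact and harmonic functions are constant. Let $k\ge1$. Passing to a finite cover, we may assume that $\pi_1(M)=\Z^k$. Condition \eqref{unif} holds by compactness. We follow the argument of Moser--Struwe \cite{MS} for periodic equations.

Let $u\in\cH_1$. The gradient estimate \cite[Theorem 1.1]{X} shows that $u$ is Lipschitz. Each deck transformation $\gamma$ has bounded displacement, since the deck group is abelian and cocompact. Hence $u\circ\gamma-u$ is a bounded difference of harmonic functions. By \eqref{holder} with $s\to\infty$, it is a constant $\xi_u(\gamma)$. This defines a Lipschitz map
\[
u\longmapsto(u(o),\xi_u)\in\R\times H^1(M;\R).
\]
It is onto by Lemma \ref{forms}, because functions satisfying \eqref{par} are harmonic, and so are their positive multiples.

Let $w=u-v$ with $u,v\in\cH_1$, and let $D$ be a ball about $o$ containing a fundamental domain. By \eqref{holder} and equivariance, for a sufficiently large fixed $R$,
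\[
\osc_Dw\le\tfrac12\osc_{B_R(o)}w\le\tfrac12\osc_Dw+C'|\xi_u-\xi_v| ,
\]
where $C'$ depends only on $(M,F,m)$. Thus $|w|\le|w(o)|+C''|\xi_u-\xi_v|(1+r)$, and the map is bi-Lipschitz.

If $k=n$, then $F$ is locally Minkowski by Theorem \ref{main}(c). Conversely, if $F$ is locally Minkowski, then $\widetilde M$ is diffeomorphic to $\R^n$ by the Cartan--Hadamard theorem, and $k=n$.\qed

\end{document}
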